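# The space of exact fillings of a planar contact manifold is a Hurwitz space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wendl proved that the symplectic fillings of a planar contact 3-manifold are Lefschetz fibrations. For exact fillings, this theorem and its later refinements describe the set of components of the moduli space of fillings. We determine the whole weak homotopy type of that space. It is that of an explicit complex manifold: a Hurwitz space of Lefschetz fibrations in which certain critical values may collide. This gives the weak homotopy type of the compactly supported symplectomorphism group of every exact filling of a planar contact manifold, and a formula for its symplectic mapping class group. The theorem also holds over base surfaces other than the disc. There it produces Stein surfaces of finite type whose symplectic mapping class groups are free of infinite rank.

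## 1. Introduction

### 1.1 Previous results

Wendl [We] proved that every strong filling of a planar contact manifold is, after enlargement, a Lefschetz fibration over the disc extending a given planar open book. He proved an analogue for $T^3$ over the annulus, and stability of these fibrations in one-parameter families. Niederkrüger and Wendl [NW] extended the planar result to weak fillings.

Lisi, Van Horn-Morris and Wendl [LVW2] showed that deformation classes of minimal strong, exact and Stein fillings all correspond bijectively to allowable Lefschetz fibrations. Their theorem covers all Lefschetz-amenable planar spinal open books. Min, Roy and Wang [MRW] treated the non-amenable case. Baykur [Ba] showed that a planar contact manifold can have infinitely many Stein fillings.

These results concern $\pi_0$ of the space of fillings. Its higher homotopy groups are those of the classifying spaces $B\mathrm{Symp}_c$, which have been computed for particular manifolds:

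- $\mathbb C^2$ by Gromov [Gr], $T^*S^2$ by Seidel [Se], and $T^*T^2$ by Wendl [We];
- $\mathbb C\times\mathbb C^*$ and $T^*\mathbb{RP}^2$ by Evans [Ev];
- the $A_n$ Milnor fibres by Evans and Wu [Ev, Wu];
- the rational balls $B_{p,q}$ and the neighbourhood of the Whitney sphere by Adaloglou, Bargalló i Gómez and Hauber [ABH].

See also Hind [Hi] and Buck [Bu] for work on particular fillings of lens spaces. I know of no previous result covering all planar fillings, even for $\pi_0\mathrm{Symp}_c$.

### 1.2 Definitions

Let $P$ be a compact connected oriented surface of genus zero with $k\ge1$ boundary components. Let $\Sigma$ be any compact connected oriented surface with nonempty boundary. Mapping class groups $\mathrm{Mod}(\cdot)$ fix the boundary pointwise. We write $t_c$ for the right-handed Dehn twist about $c$, and $D$ for the closed unit disc.

Let $\varphi$ be a $P$-bundle over $\partial\Sigma$ with structure group $\mathrm{Diff}(P,\partial P)$. Gluing its total space to $\Sigma\times\partial P$ gives a closed 3-manifold with a spinal open book. This supports a contact structure, unique up to isotopy [LVW1]. Call the contact manifold $M(\Sigma,P,\varphi)$. For $\Sigma=D$, the bundle is given by its monodromy $\varphi\in\mathrm{Mod}(P)$, and one obtains exactly the planar contact manifolds. The standard $T^3$ arises when $\Sigma$ and $P$ are annuli and $\varphi$ is trivial.

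**The space of fillings.** Given a contact 3-manifold $M$, consider connected 4-manifolds $V$ identified, outside a compact set, with the positive end of the symplectization of $M$. Only the germ of this identification at infinity is retained. Let $\Lambda(V)$ be the space of 1-forms $\lambda$ such that $d\lambda$ is symplectic and $\lambda$ is the canonical Liouville form outside a compact set. Put
$$\mathcal F(M)=\coprod_{[V]}\Lambda(V)/\!\!/\mathrm{Diff}_c(V),$$
where $/\!\!/$ denotes the homotopy quotient.

The primitives in $\Lambda(V)$ of a given symplectic form make up a convex set. Moser's argument with parameters therefore shows that the component of $(V,\lambda)$ is weakly equivalent to $B\mathrm{Symp}_c(V,d\lambda)$. The components correspond to completed exact fillings, up to symplectomorphisms equal to the identity at infinity.

**The Hurwitz space.** A collection $\Gamma$ of disjoint simple closed curves in $\operatorname{int}P$ is *simple* if every component of $P\setminus\Gamma$ contains a component of $\partial P$. Write $T_\Gamma=\prod_{\gamma\in\Gamma}t_\gamma$.

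A point of $\mathcal H(\Sigma,P,\varphi)$ consists of a finite set $Z\subset\operatorname{int}\Sigma$ and an extension of $\varphi$ to a bundle over $\Sigma\setminus Z$, up to isomorphism relative to $\partial\Sigma$. We require the monodromy around each $z\in Z$ to be $T_{\Gamma_z}$ for a nonempty simple collection $\Gamma_z$. For $\Sigma=D$, such an extension is just a homomorphism $\pi_1(D\setminus Z,1)\to\mathrm{Mod}(P)$ with these local monodromies and with boundary value $\varphi$.

In §3 we make $\mathcal H$ a complex manifold. It has one local coordinate for each curve of each $\Gamma_z$, recording the point at which that curve is twisted. Thus critical values may collide exactly when their vanishing cycles form a simple collection.

By a *Lefschetz fibration* $E\to\Sigma$ we mean an allowable one with fibre $P$ and trivialized horizontal boundary $\Sigma\times\partial P$. Such a trivialization always exists over $D$. The total space has a Liouville structure, canonical up to homotopy and of Stein type [LVW1]. Its completion $\widehat E$ is well defined up to symplectomorphism [CE, Proposition 11.8]. The monodromy of $E$ is a point of $\mathcal H$, and we write $\mathcal H_E$ for the component containing it.

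### 1.3 New results

The symbol $\simeq$ denotes weak homotopy equivalence.

**Main Theorem.**

1. For all $\Sigma,P,\varphi$ as above,
$$\mathcal F\big(M(\Sigma,P,\varphi)\big)\simeq\mathcal H(\Sigma,P,\varphi)\times\mathrm{Mod}(\Sigma)^{k-1}.$$
In particular, $\mathcal F(M)\simeq\mathcal H(D,P,\varphi)$ for every planar open book $(P,\varphi)$ supporting a contact manifold $M$.
2. If $E\to\Sigma$ is a Lefschetz fibration with $n$ critical points, then
$$B\mathrm{Symp}_c(\widehat E)\simeq\mathcal H_E,$$
a complex manifold of dimension $n$.

The theorem is about exact fillings. It makes no claim about the symplectomorphism groups of non-exact ones.

By [We, LVW2], every completed exact filling of a planar contact manifold is $\widehat E$ for some $E\to D$. The next corollary therefore applies to all of them.

**Corollary A.** Let $E\to D$ have vanishing cycles $\mathbf c=(c_1,\dots,c_n)$, and let the braid group $\mathrm{Br}_n$ act on such tuples by Hurwitz moves. Then
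$$\pi_0\mathrm{Symp}_c(\widehat E)\cong\mathrm{Stab}(\mathbf c)/N(\mathbf c).$$
Here $N(\mathbf c)$ is generated by the braids $\beta^{-1}\sigma_1^2\beta$ for which the first two curves of $\beta\cdot\mathbf c$ are disjoint and non-isotopic. If there are no such $\beta$, the components of $\mathrm{Symp}_c(\widehat E)$ are weakly contractible.

**Corollary B.**

1. If $P$ is an annulus and $E\to\Sigma$ has $n$ critical points, then $\mathrm{Symp}_c(\widehat E)$ is weakly equivalent to the discrete group $\ker\big(\mathrm{Br}_n(\Sigma)\to H_1(\Sigma)\big)$. For $n=1$ and $\chi(\Sigma)<0$, this group is free of infinite rank.
2. There is a Stein surface of finite type with $B\mathrm{Symp}_c\simeq\bigvee_{i=1}^\infty S^3$.

Keating and Smith [KS] found the first finite type manifold with infinitely generated $\pi_0\mathrm{Symp}_c$, in real dimension six. Part 1 gives examples in real dimension four.

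**Corollary C.** Let $W_{a,b}$ be the completed Stein surface obtained by attaching a handle to $B^4$ along the standard Legendrian unknot with $a$ positive and $b$ negative stabilizations. It is diffeomorphic to the plane bundle over $S^2$ of Euler number $-p$, where $p=a+b+2$. Then
$$\mathrm{Symp}_c(W_{a,b})\simeq\begin{cases}\Omega S^{2p-3}&\text{if }ab=0,\\ \text{a point}&\text{if }ab>0.\end{cases}$$

### 1.4 Method and credits

In families with several parameters, singular fibres with many nodes cannot be avoided. We handle them without gluing analysis. The open book $(P,T_\Gamma)$ around such a fibre destabilizes to one with trivial monodromy. So the same piece of the filling has a second fibration with no singular fibres, and its space of fillings is contractible. A local-to-global argument finishes the proof.

Capping the pages goes back to Eliashberg [El] and Etnyre [Et1]. The foliation by spheres follows Gromov [Gr] and McDuff [McD], and the construction of taming forms follows Thurston and Gompf [Go]. The passage from braids preserving the monodromy to symplectomorphisms appears in Auroux–Muñoz–Presas [AMP]. Hurwitz spaces with collisions have been studied in topology by Bianchi [Bi].

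## 2. Conventions and standard tools

Spaces of objects that are standard near a closed set, or near infinity, carry the direct limit $C^\infty$ topology. A compact family is then standard on a common neighbourhood. Up to homotopy, a map from a compact manifold $B$ to one of our homotopy quotients is a bundle of 4-manifolds over $B$ with a continuous family of fibrewise structures. A homotopy is such a family over $B\times[0,1]$.

We use positivity of intersections, the adjunction formula, Gromov compactness, and the contractibility of the space of tame complex structures [MS]. We also use the following facts.

**(T1)** For a compact connected oriented surface with nonempty boundary, the components of the diffeomorphism group relative to the boundary are contractible (Smale, Earle–Schatz [ES]).

**(T2)** An embedded $J$-holomorphic sphere of square zero in a 4-manifold is regular, for every $J$. The nearby $J$-spheres smoothly foliate a neighbourhood of it. This foliation persists and varies continuously in $C^\infty$ when $J$ is perturbed [McD, MS].

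**(T3)** Positive stabilization of an open book does not change the supported contact manifold (Giroux; see [Et2]).

**(T4)** Let $\Phi$ be a continuous map and $\mathcal U$ a basis for the topology of its target. If $\Phi^{-1}(U)\to U$ is a weak equivalence for all $U\in\mathcal U$, then $\Phi$ is a weak equivalence [McC, Theorem 6].

Finally, we need two elementary facts, used in the same way in [Go].

**(T5)** Let $\eta,\sigma$ be 2-forms on an almost complex manifold. Suppose that $\sigma(v,Jv)\ge0$ for all $v$, and that $\eta(v,Jv)>0$ whenever $v\ne0$ and $\sigma(v,Jv)=0$. Then on any compact set, $\eta+K\sigma$ tames $J$ for large $K$.

**(T6)** If a real endomorphism $G$ has no real eigenvalue, then $\mathbf j(G)=G(-G^2)^{-1/2}$ is a complex structure. It depends smoothly on $G$, preserves every $G$-invariant subspace, and equals $G$ if $G^2=-1$.

We apply (T6) to convex combinations of two complex structures on $\mathbb R^4$ in two cases. In the first, they are close to each other. In the second, they preserve a common plane and induce the same orientations on that plane and on the quotient. A convex combination is then block triangular, with trace-free diagonal blocks of positive determinant, so it has no real eigenvalue.

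## 3. Charts on the Hurwitz space

Call a simple closed curve in $P$ *essential* if it does not bound a disc. Since $P$ is planar, this means that it is nonzero in homology.

**Lemma 1.** Let $\Gamma$ be simple, possibly empty. If $t_{c_1}\cdots t_{c_n}=T_\Gamma$ with all $c_i$ essential, then up to isotopy the $c_i$ are the curves of $\Gamma$, each occurring once.

*Proof.* Dehn twists act trivially on $H_1(P)$. So for an arc $a$, the cycle $t_{c_1}\cdots t_{c_n}(a)-a$ represents $\sum_i\langle a,c_i\rangle[c_i]$, up to a universal sign. The pairing between $H_1(P,\partial P)$ and $H_1(P)$ is perfect, so
$$\sum_i[c_i]\otimes[c_i]=\sum_{\gamma\in\Gamma}[\gamma]\otimes[\gamma].$$

Because $\Gamma$ is simple, each $\gamma\in\Gamma$ has a *dual arc* $a_\gamma$. This arc joins two distinct boundary components, meets $\gamma$ once, and misses the rest of $\Gamma$. Hence the classes $[\gamma]$ are part of an integral basis. In that basis the right side is the matrix $\mathrm{diag}(1,\dots,1,0,\dots,0)$.

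The diagonal entries show that each of the first $|\Gamma|$ coordinates is nonzero for exactly one $c_i$, where it is $\pm1$. They also show that all other coordinates vanish. The off-diagonal entries then show that no $c_i$ has two nonzero coordinates. Thus $n=|\Gamma|$, and the $[c_i]$ are the $[\gamma]$ up to order and sign.

Now induct on $|\Gamma|$. The dual graph of $\Gamma$ is a tree. If $\Gamma\neq\emptyset$, choose a region $R$ adjacent to just one curve $\gamma$. Join the components of $\partial P$ in $R$ by a chain of disjoint arcs in $R$. These arcs are fixed by $T_\Gamma$.

A right-handed twist moves every arc weakly to the right at its initial point [HKM], and it fixes an arc only if the twisting curve can be isotoped off it. Hence a product of right-handed twists fixes an arc only if every twisting curve can be isotoped off it.

So all $c_i$ can be isotoped off the chain. They can then be isotoped off $R$, which is a regular neighbourhood of the chain and the boundary components it joins. The curve $c_i$ homologous to $\pm\gamma$ separates $\partial P$ as $\gamma$ does, so it cobounds an annulus with $\gamma$. The twist $t_\gamma$ commutes with all the other twists. Cancel it and apply the induction hypothesis. ∎

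Fix a complex structure on $\Sigma$ with a closed boundary collar $A$ whose components are annuli $\{r_0\le|w|\le1\}$, with $\partial\Sigma$ given by $|w|=1$.

Let $h\in\mathcal H$ have singular set $Z$. Choose disjoint closed holomorphic coordinate discs $\Delta_z\subset\operatorname{int}\Sigma$ centred at the points $z\in Z$, and let $\Delta$ be their union. Define $U(h,\Delta)$ to be the set of $h'\in\mathcal H$ whose singular set lies in $\operatorname{int}\Delta$ and whose bundle over $\Sigma\setminus\operatorname{int}\Delta$ is isomorphic to that of $h$, relative to $\partial\Sigma$. Such an isomorphism is unique up to isotopy, by (T1) and the connectedness of $\Sigma\setminus\operatorname{int}\Delta$.

By Lemma 1, the local monodromies of $h'$ in $\Delta_z$ commute and partition $\Gamma_z$. Every placement of the curves of $\Gamma_z$ at points of $\operatorname{int}\Delta_z$ occurs, because subcollections of simple collections are simple. Therefore
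$$U(h,\Delta)\cong\prod_{z\in Z}(\operatorname{int}\Delta_z)^{\Gamma_z}.\tag{1}$$

If $h'\in U(h,\Delta)$ and $\Delta'$ is small, then $U(h',\Delta')$ is a product of small discs in (1). So the sets $U(h,\Delta)$ form a basis for a topology, and they are contractible. The topology is Hausdorff, since distinct points differ either in their singular sets or in their bundles outside small discs. The transition maps permute coordinates, so $\mathcal H$ is a complex manifold.

## 4. Replacing Liouville forms by almost complex structures

### 4.1 The model at infinity

Extend $\varphi$ over $A$ and attach $k$ *caps* $A\times D$ along the horizontal boundary. This gives an $S^2$-bundle $p:N\to A$. Choose an almost complex structure $J_0$ on $N$ that induces its orientation, makes $p$ holomorphic, and is the product structure on the caps. We call $(N,J_0)$ a *boundary model*. Everything below holds for any boundary model.

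Extend each cap to $\Sigma\times D$, with the product complex structure and fibre coordinate $\zeta$. Let $S_j=\Sigma\times\{0\}$ in the $j$th cap. Write $S=\bigcup S_j$ and $N_\partial=p^{-1}(\partial\Sigma)$. Put $d^cg=dg\circ J_0$ and
$$\ell(\zeta)=-\log|\zeta|+|\zeta|^2/4.$$

**Lemma 2.** There are a deleted neighbourhood $Y$ of $N_\partial\cup S$ and a function $\psi$ on $Y$, tending to $+\infty$ at $N_\partial\cup S$, with the following properties.

1. The form $-dd^c\psi$ tames $J_0$.
2. Near $S$, the function $\psi$ is $\ell(\zeta)$ plus a strictly subharmonic function on $\operatorname{int}\Sigma$.
3. With $\lambda_0=-d^ce^\psi$, the manifold $(Y,\lambda_0)$ is a positive half of the symplectization of $M(\Sigma,P,\varphi)$.

*Proof.* Open Riemann surfaces carry strictly subharmonic functions. On compact sets this condition is open and convex. A partition of unity on $A$ and a cutoff therefore give a function $g$ on $N$ that is fibrewise strictly subharmonic outside $\{|\zeta|<1/4\}$ and vanishes on $\{|\zeta|\le1/8\}$.

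Choose a convex nondecreasing $\kappa$ such that $\kappa(\ell)$ is constant near $|\zeta|=1$ and equals $\ell$ for $|\zeta|\le1/2$. Extend $\kappa(\ell)$ by that constant outside the caps. For small $\varepsilon>0$, the function $f=\varepsilon g+\kappa(\ell)$ is fibrewise strictly subharmonic on $N\setminus S$. Extend it by $\ell$ over $\Sigma\times\{0<|\zeta|\le1/8\}$.

The same recipe gives a strictly subharmonic function $u$ on $\operatorname{int}\Sigma$ equal to $-\log(1-|w|^2)$ near the boundary. The form $-dd^cu$ dominates an area form on $\Sigma$. Set
$$\psi=f+K\,u\circ p,\qquad\alpha=-d^c\psi.$$
For large $K$ the form $d\alpha$ tames $J_0$. This is clear in the product region $|\zeta|\le1/8$, and follows from (T5) elsewhere.

Let $Y$ be $\{|\zeta|\le1/16\}\cup\{|w|\ge r_1\}$ with $N_\partial\cup S$ removed, where $r_1$ is close to $1$. Round its corner in the product region along a monotone curve in the $(|w|,|\zeta|)$-plane. For $r_1$ close enough to $1$, the function $\psi$ has no critical point in $Y$.

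Let $v$ be the Liouville field of $\alpha$. In the product region it is the sum of the Liouville fields of the two factors, so it crosses $\partial Y$ into $Y$. On the rest of $\{|w|=r_1\}$ we have
$$\alpha=-d^cf+Kr_1u'(r_1)\,d\arg w,\qquad d\alpha=-dd^cf.$$
Since $u'(r_1)\to\infty$ as $r_1\to1$, we may assume that $\alpha\wedge d\alpha>0$ there. So $v$ crosses all of $\partial Y$ into $Y$.

The form $d\alpha$ is positive on the interiors of the pages $\{\arg w=\text{const}\}$ of $\partial Y$. On the face $\{|\zeta|=1/16\}$, the Reeb field is positively tangent to the circle fibres. These are the conditions for a Giroux form in [LVW1], so $\partial Y$ is the contact manifold $M(\Sigma,P,\varphi)$.

Finally, $d\psi(v)=d\alpha(v,J_0v)>0$. The Liouville field of $\lambda_0=e^\psi\alpha$ is $v/(1+d\psi(v))$. Along it, $\psi$ increases at a rate in $(0,1)$. Since $\psi$ is proper and bounded below on $Y$, the flow identifies $Y$ with $[0,\infty)\times\partial Y$. ∎

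### 4.2 Marked pairs

A *marked pair* for $N$ consists of:

- a compact connected oriented 4-manifold $X$, identified with $N$ near its boundary $\partial X=N_\partial$, where only the germ of the identification is retained;
- disjoint properly embedded surfaces $S_1,\dots,S_k\subset X$ extending the sections of $N$;
- a parametrization $\Sigma\to S_1$, and isotopy classes of parametrizations $\Sigma\to S_j$ for $j\ge2$;
- a homotopy class of normal framings of each $S_j$.

All of these data, and the isotopies and homotopies, are standard near $\partial X$. We again write $S=\bigcup S_j$. Let $\mathrm{Aut}(X)$ be the group of diffeomorphisms preserving the data.

A closed 2-form on an open subset of $X$ is *admissible* if its integral over each 2-cycle $C$ in that subset is $C\cdot S$. Let $\mathcal J(X)$ be the space of almost complex structures $J$ on $X$ such that:

- $J=J_0$ near $\partial X$;
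- $S$ is $J$-holomorphic;
- $J$ is tamed on $\operatorname{int}X$ by some admissible form.

Put
$$\mathcal M(N)=\coprod_{[X]}\mathcal J(X)/\!\!/\mathrm{Aut}(X).$$

**Proposition 3.** $\mathcal M(N)\simeq\mathcal F(M(\Sigma,P,\varphi))$.

*Proof.* By Lemma 2, each $V$ in the definition of $\mathcal F$ compactifies to a marked pair $X=V\cup N_\partial\cup S$.

Conversely, given a marked pair, consider the germs of identifications of a neighbourhood of $S$ with the caps, compatible with the markings and standard near $\partial X$. They form a weakly contractible space. This follows from (T1), the tubular neighbourhood theorem, and the contractibility of the components of $\mathrm{Map}((\Sigma,\partial\Sigma),(GL_2^+(\mathbb R),1))$. By isotopy extension, $V\mapsto X$ is a bijection on isomorphism classes, and $\mathrm{Diff}_c(V)\to\mathrm{Aut}(X)$ is a weak equivalence.

Let $\mathcal J_0(X)\subset\mathcal J(X)$ consist of the structures that also equal $J_0$ near $S$. It remains to show that
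$$\mathcal J(X)\simeq\mathcal J_0(X)\simeq\Lambda(V)$$
through $\mathrm{Diff}_c(V)$-equivariant maps.

**Step 1: the inclusion $\mathcal J_0(X)\subset\mathcal J(X)$ is a weak equivalence.** Let $J_b$ be a family in $\mathcal J(X)$ over a ball $B$, lying in $\mathcal J_0(X)$ over $\partial B$. A partition of unity on $B$ gives a continuous family of admissible taming forms $\omega_b$. We make three deformations. Each is constant near $\partial X$ and stays in $\mathcal J_0(X)$ over $\partial B$.

*(i) Arrange that $J_b=J_0$ on $TS$.* At a point of $S$, split $TX=TS\oplus TS^{\omega_b}$. A tame complex structure preserving $TS$ is block triangular. Scaling its off-diagonal block to zero preserves tameness. So the space of these structures is contractible, and so is the subspace on which the first block equals $J_0|_{TS}$. We can therefore make the required deformation along $B\times S$. It extends to $B\times X$ by homotopy extension in the bundle of tame structures.

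*(ii) Arrange that $J_b=J_0$ on $TX|_S$.* Along $S$ put $R_b=\frac12(1-J_0J_b)$. Then $R_bJ_b=J_0R_b$, and $R_b$ is the identity on $TS$. On the normal bundle it has positive eigenvalues, because $J_0$ and $J_b$ induce the same orientation there. Thus $R_{b,t}=(1-t)+tR_b$ is invertible for $0\le t\le1$.

In a tubular neighbourhood of $S$, take the fibrewise linear vector fields vanishing on $S$ with linearization $\dot R_{b,t}R_{b,t}^{-1}$, and cut them off. Their flow fixes $S$ and has derivative $R_{b,t}$ along $S$. Push $J_b$ and $\omega_b$ forward by this flow.

*(iii) Arrange that $J_b=J_0$ near $S$.* Use $\mathbf j((1-t\chi)J_b+t\chi J_0)$, where $\chi$ equals $1$ near $S$ and is supported very close to $S$. This deformation is $C^0$-small and supported in a compact subset of $\operatorname{int}X$. So it preserves tameness.

**Step 2: comparison of the taming conditions.** Let $J$ be an almost complex structure on $X$ equal to $J_0$ near $\partial X\cup S$. We claim that $J\in\mathcal J_0(X)$ if and only if $J|_V$ is tamed by $d\lambda$ for some $\lambda\in\Lambda(V)$.

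Choose $s>\max_{\partial Y}\psi$ with $J=J_0$ on $\{\psi\ge s\}$. On that set,
$$(-d\psi\wedge d^c\psi)(e,Je)=d\psi(e)^2+d\psi(Je)^2\ge0\tag{2}$$
for every tangent vector $e$.

Suppose that an admissible $\omega$ tames $J$. Its periods on $V$ vanish, so $\omega|_V=d\mu$. Choose a nondecreasing $\rho$ equal to $0$ below $s$ and to $1$ above $s+1$. Choose a compactly supported $\chi$ on $V$ equal to $1$ outside $\{\psi>s+2\}$. By (2), for small $\varepsilon>0$ the differential of
$$\lambda=\varepsilon\chi\mu+\rho(\psi)\lambda_0$$
tames $J$. In particular $\lambda\in\Lambda(V)$.

Conversely, suppose that $d\lambda$ tames $J|_V$. Choose a convex $\kappa$ that is constant below $s$ and has slope $1/2\pi$ above $s+1$. Put $\tau=-dd^c\kappa(\psi)$, extended by zero. By (2), $\tau(e,Je)\geq0$ everywhere. By Lemma 2, $\tau$ extends smoothly over $\operatorname{int}X$ and tames $J$ outside a compact subset of $V$.

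Near $S$, the primitive $-d^c\kappa(\psi)$ is $-\frac1{2\pi}d\arg\zeta$ plus a smooth form. So $\tau$ is admissible by Stokes' theorem. Choose a compactly supported $\chi$ on $V$ equal to $1$ near the set where $\tau$ fails to tame $J$. For small $\varepsilon>0$, the admissible form $\tau+\varepsilon\,d(\chi\lambda)$ tames $J$. This proves the claim.

**Step 3.** Consider the space of pairs $(\lambda,J)\in\Lambda(V)\times\mathcal J_0(X)$ such that $d\lambda$ tames $J$. For each of its two projections, any family over a ball has a lift extending a given lift over the boundary sphere. For the projection to $\Lambda(V)$, use Step 2 and the contractibility of the space of tame structures. For the projection to $\mathcal J_0(X)$, use Step 2 and a partition of unity, since taming is open in $J$ and convex in $\lambda$. Both projections are therefore equivariant weak equivalences. ∎

## 5. The monodromy map

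Let $\mathcal D$ be the group of orientation-preserving diffeomorphisms of $S^2$ fixing $k$ points and a tangent ray at each. Capping gives a weak equivalence $\mathrm{Diff}(P,\partial P)\to\mathcal D$. Thus $\pi_0\mathcal D=\mathrm{Mod}(P)$, and the components of $\mathcal D$ are weakly contractible. We may therefore regard an $S^2$-bundle with $k$ disjoint framed sections as a $P$-bundle.

Fix $J\in\mathcal J(X)$. No genericity is assumed. Let $F$ be the class of a fibre of $N$ near one boundary component. A *leaf* is the image of a stable genus zero $J$-curve in class $F$.

**Proposition 4.**

1. The leaves partition $X$, and each meets each $S_j$ exactly once, transversely. Intersection with $S_1$ defines a continuous map $\pi:X\to\Sigma$, equal to $p$ near $\partial X$.
2. Outside a finite set $Z\subset\operatorname{int}\Sigma$, the map $\pi$ is a smooth $S^2$-bundle with framed sections $S_j$.
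3. The monodromy around each $z\in Z$ is $T_\Gamma$ for a nonempty simple collection $\Gamma$.

*Proof.* The fibres in $\partial X$ are already given, so we work in the interior. Write a stable curve in class $F$ as $\sum_{i=1}^r m_iC_i$, where the $C_i$ are distinct simple curves.

Let $F'$ be any fibre in a collar where $J=J_0$. Then $F\cdot F'=0$ and $C_i\cdot F'\ge0$, so $C_i\cdot F'=0$ for all $i$. Hence a leaf either is a collar fibre or avoids the collar, and Gromov compactness applies. We also obtain $C_i\cdot F=0$.

*Structure of a leaf.* Admissibility gives $C_i\cdot S>0$. On the other hand,
$$\sum_i m_i\,C_i\cdot S_j=F\cdot S_j=1,$$
and all terms are nonnegative. So every $m_i$ is $1$, every component meets $S$, and each $S_j$ meets the leaf once, transversely, at a smooth point.

Adjunction gives $c_1(C_i)=C_i^2+2-2\delta_i$, where $\delta_i\ge0$ vanishes exactly when $C_i$ is embedded. Summing and using $c_1(F)=2$ and $F^2=0$, we get
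$$\sum_{i<l}C_i\cdot C_l+\sum_i\delta_i=r-1.$$
The first sum is at least $r-1$ by connectedness. So the components are embedded, they meet transversely, and their intersection graph is a tree. In particular there are no triple points.

*The partition.* Since $C_i\cdot F=0$, a component of one leaf that meets a second leaf is contained in it. By connectedness, two leaves are equal or disjoint.

If $r>1$, then $C_i\cdot F=0$ gives $C_i^2<0$. Choosing one component from each singular leaf gives mutually orthogonal classes of nonzero square. So there are at most $b_2(X)$ singular leaves.

The complement of the singular leaves is connected. Within it, the union of the smooth leaves is nonempty, open by (T2), and closed by compactness. So the leaves cover $X$. Compactness also gives the continuity of $\pi$, and (T2) gives part 2.

*Local monodromy.* Let $C=\pi^{-1}(z)$ be singular. Around each node choose a small smooth bidisc $\{|x|,|y|\le1\}$, disjoint from $S$, in which the branches of $C$ are the oriented coordinate axes. Let $\delta$ be a small closed disc about $z$.

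By Gromov convergence, for $t\in\delta\setminus\{z\}$ the leaf $\pi^{-1}(t)$ meets each bidisc in an annulus, and elsewhere it is a $C^\infty$-small normal graph over $C$. Choose the normal projection to be $(x,y)\mapsto x$ near $|x|=1$ and $(x,y)\mapsto y$ near $|y|=1$, and to have small discs in the $S_j$ among its fibres.

This projection trivializes the complement of the annuli over all of $\delta$, together with the marked points. The framings extend over $\delta$, so they are homotopically constant in this trivialization. The monodromy is therefore $\prod_{\gamma\in\Gamma}t_\gamma^{e_\gamma}$, where $\Gamma$ consists of the cores of the annuli. The collection $\Gamma$ is simple because every component of $C$ meets $S$.

It remains to show that $e_\gamma=1$. Over $\partial\delta$, the annuli at one node sweep out a copy of $T^2\times[0,1]$ in $\{xy\ne0\}$. Its two boundary tori have the sections $\{x=1\}$ and $\{y=1\}$. Up to a universal sign, the difference of their homology classes is $e_\gamma$ times the core.

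On the transversal $\{x=1\}$, the $y$-coordinate of $\pi^{-1}(t)$ is a continuous injective function of $t\in\delta$ that vanishes at $z$. It preserves orientation, because this transversal and $S_1$ both meet the leaves positively. So it has winding number $+1$ on $\partial\delta$. The same holds with $x$ and $y$ exchanged.

Thus in $H_1((\mathbb C^*)^2)=\mathbb Z^2$, the two sections represent $(0,1)$ and $(1,0)$. The core, oriented as the boundary circle $|x|=1$, represents $(1,-1)$. These classes determine $e_\gamma$, and they are the same as for the Lefschetz model $xy=t$. Hence $e_\gamma=1$. ∎

Proposition 4 assigns to $J$ a point $h(J)\in\mathcal H$. For $j\ge2$, the homeomorphism $\pi|_{S_j}$, composed with the parametrization of $S_j$, also gives an element of $\pi_0\mathrm{Homeo}(\Sigma,\partial\Sigma)=\mathrm{Mod}(\Sigma)$. These data are $\mathrm{Aut}(X)$-invariant, so they define
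$$\Phi:\mathcal M(N)\longrightarrow\mathcal H\times\mathrm{Mod}(\Sigma)^{k-1}.$$

The map $\Phi$ is continuous. Indeed, choose discs $\Delta$ for $h(J)$. By (T2), the compact family of smooth leaves over $\Sigma\setminus\operatorname{int}\Delta$ persists for $J'$ near $J$. Hence $h(J')\in U(h(J),\Delta)$. The maps $\pi|_{S_j}$ change only slightly outside a union of discs, so their isotopy classes are unchanged, by the Alexander trick.

## 6. Proof of the Main Theorem

### 6.1 Patching taming forms

**Lemma 5.** Let $X$ be a marked pair, and let $J$ be an almost complex structure equal to $J_0$ near $\partial X$ for which $S$ is holomorphic. Let $\pi:X\to\Sigma$ be continuous. Let $\Delta'\subset\operatorname{int}\Delta$ be finite unions of disjoint closed discs in $\operatorname{int}\Sigma$, possibly empty. Suppose that:

- over $\Sigma\setminus\Delta'$, the map $\pi$ is a smooth $S^2$-bundle with $J$-holomorphic fibres and with sections $S_j$;
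- on $\pi^{-1}(\operatorname{int}\Delta)$, an admissible form $\omega_0$ tames $J$.

Then $J\in\mathcal J(X)$.

*Proof.* Choose any admissible form $\eta$ on $X$. Cover $\Sigma$ by $O_0=\operatorname{int}\Delta$ and finitely many contractible open sets $O_i\subset\Sigma\setminus\Delta'$. For $i>0$, let $\omega_i$ be the pullback to $\pi^{-1}(O_i)\cong O_i\times S^2$ of a positive area form of total area $k$. Each $\omega_i$, including $\omega_0$, is admissible, so $\omega_i=\eta+d\alpha_i$.

With a subordinate partition of unity $\rho_i$, put
$$\omega'=\eta+d\Big(\sum_i(\rho_i\circ\pi)\alpha_i\Big).$$
This form is smooth because $\rho_0=1$ near $\Delta'$. It equals $\omega_0$ over the complement of $\operatorname{supp}(1-\rho_0)$. On each fibre over $\Sigma\setminus\Delta'$ it restricts to $\sum\rho_i\omega_i>0$.

Choose a 2-form $\sigma\ge0$ on $\Sigma$ that vanishes near $\Delta'$ and is positive on $\operatorname{supp}(1-\rho_0)$. Since $\Sigma$ has boundary and $\Delta'$ is a union of discs, $\sigma$ has a primitive vanishing near $\Delta'$. So $\pi^*\sigma$ is smooth and exact. It is nonnegative on complex lines, and where $\sigma>0$ it vanishes only on the vertical ones. By (T5), the admissible form $\omega'+K\pi^*\sigma$ tames $J$ for large $K$. ∎

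### 6.2 Cutting along smooth leaves

Fix a basic open set $U=U(h,\Delta)\times\{m\}$ in the target of $\Phi$. Let $Q\to\Sigma\setminus Z$ be the capped $S^2$-bundle representing $h$, equal to $N$ near $\partial\Sigma$. Choose an almost complex structure $J_Q$ on $Q$ that makes the projection holomorphic, is a product on the caps, and equals $J_0$ near $\partial\Sigma$. Its restriction over a collar of $\partial\Delta_z$ in $\Delta_z$ is a boundary model $N_z$ for $(D,P,T_{\Gamma_z})$.

**Proposition 6.** If $\mathcal M(N_z)$ is weakly contractible for every $z\in Z$, then so is $\Phi^{-1}(U)$. This includes the case $Z=\emptyset$.

*Proof.* *Gluing.* Given $(X_z,J_z)\in\mathcal M(N_z)$ for each $z$, glue these manifolds to $Q|_{\Sigma\setminus\operatorname{int}\Delta}$. The sections, the framings and the parametrizations of $S_1$ fit together. So do the projection of $Q$ and the maps given by Proposition 4 on the $X_z$.

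By Lemma 5, the glued almost complex structure is tamed by an admissible form. Mark $S_2,\dots,S_k$ by the unique isotopy classes for which the second component of $\Phi$ is $m$. The fibres of $Q$ are leaves, so the result lies in $\Phi^{-1}(U)$. In particular $\Phi^{-1}(U)$ is nonempty.

This construction works in families. By hypothesis, any glued family over a sphere is homotopic to a constant family. It therefore suffices to show that every family $(X_b,J_b)$ in $\Phi^{-1}(U)$ over a sphere $B$, of any dimension $\geq 0$, is homotopic in $\Phi^{-1}(U)$ to a glued family.

*Trivializing the outer part.* By compactness of $B$, there are unions of concentric discs with $\Delta'\subset\operatorname{int}\Delta''$ and $\Delta''\subset\operatorname{int}\Delta$ such that all singular values of all $\pi_b$ lie in $\operatorname{int}\Delta'$. Put $\Sigma'=\Sigma\setminus\operatorname{int}\Delta'$. Choose representatives of the normal framings continuously in $b$. This is possible because the representatives form a contractible space.

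For each $b$, consider the bundle isomorphisms
$$Q|_{\Sigma'}\longrightarrow\pi_b^{-1}(\Sigma')$$
that cover the identity, are standard near $\partial\Sigma$, and match the sections and the rays given by their framings. They are the sections, prescribed near $\partial\Sigma$, of a bundle over $\Sigma'$ with fibre $\mathcal D$.

Replacing $\mathcal D$ by $\pi_0\mathcal D$ does not change the weak homotopy type of this section space. The resulting covering space has a section with the prescribed boundary values, because $h(J_b)\in U(h,\Delta)$. That section is unique because $\Sigma'$ is connected. So the space of isomorphisms is weakly contractible.

By (T2), the bundles $\pi_b^{-1}(\Sigma')$ vary continuously in $C^\infty$, hence locally trivially in $b$. We can therefore choose the isomorphisms continuously in $b$. Use them to identify $\pi_b^{-1}(\Sigma')$ with $Q|_{\Sigma'}$.

*Straightening $J$.* Choose $\rho:\Sigma\to[0,1]$ equal to $0$ on $\Delta''$ and to $1$ near $\Sigma\setminus\operatorname{int}\Delta$. Both $J_b$ and $J_Q$ preserve the vertical tangent planes and induce the same orientations. So by (T6) we may define
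$$J_{b,t}=\mathbf j\big((1-t\rho)J_b+t\rho J_Q\big),\qquad0\le t\le1.$$
This equals $J_b$ over $\Delta''$ and near $\partial X_b$. The surfaces $S_j$ and all the leaves of $J_b$ remain holomorphic. Lemma 5, applied to $\Delta'\subset\Delta''$, gives $J_{b,t}\in\mathcal J(X_b)$. The leaves do not change, so neither does $\Phi$.

At $t=1$ the structure equals $J_Q$ over a neighbourhood of $\Sigma\setminus\operatorname{int}\Delta$. Each $\pi_b^{-1}(\Delta_z)$ is a compact connected manifold with boundary collar $N_z$, and each $S_j$ meets it in a framed disc. It is thus a marked pair for $N_z$. An admissible taming form on $X_b$ restricts to one on this piece. By isotopy extension the pieces form bundles over $B$. Hence $(X_b,J_{b,1})$ is a glued family. ∎

### 6.3 The local spaces are contractible

**Proposition 7.** If $\Gamma$ is simple and $N$ is any boundary model for $(D,P,T_\Gamma)$, then $\mathcal M(N)$ is weakly contractible.

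*Proof.* Induct on $|\Gamma|$, for all planar $P$ at once.

If $\Gamma=\emptyset$, Lemma 1 shows that $\mathcal H(D,P,\mathrm{id})$ is a single point, with empty singular set. Also $\mathrm{Mod}(D)$ is trivial. So Proposition 6 applies with no hypothesis to check, and $\Phi^{-1}(U)$ is all of $\mathcal M(N)$.

Otherwise choose $\gamma\in\Gamma$ and cut $P$ along a dual arc $a_\gamma$. The result $P'$ is planar. It is connected because the arc joins distinct boundary components. The collection $\Gamma'=\Gamma\setminus\{\gamma\}$ is simple in $P'$.

The surface $P$ is $P'$ with a 1-handle attached, and $\gamma$ runs over this handle once. So $(P,T_\Gamma)$ is a positive stabilization of $(P',T_{\Gamma'})$. Let $N'$ be a boundary model for the latter. By (T3) and two applications of Proposition 3,
$$\mathcal M(N)\simeq\mathcal F(M(D,P,T_\Gamma))\cong\mathcal F(M(D,P',T_{\Gamma'}))\simeq\mathcal M(N').$$
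The last space is weakly contractible by induction. ∎

### 6.4 Conclusion

*Proof of part 1.* The sets $U(h,\Delta)\times\{m\}$ form a basis and are contractible by (1). Their preimages under $\Phi$ are weakly contractible by Propositions 6 and 7. By (T4), $\Phi$ is a weak equivalence. Now apply Proposition 3.

*Proof of part 2.* Cap the fibres of $E$ to obtain a marked pair $X$ with a projection $p:X\to\Sigma$. Choose the complex structure on $\Sigma$ to agree with the Lefschetz charts. Choose $J$ on $X$ making $p$ holomorphic, standard in the Lefschetz charts, and a product on the caps. Take its restriction over $A$ as the boundary model.

Every component of every fibre meets $S$. So the function $f$ of Lemma 2 can be constructed on all of $X\setminus S$, fibrewise strictly subharmonic and strictly plurisubharmonic near the critical points. To start this construction on a singular fibre, take a holomorphic immersion of each punctured component into some $\mathbb C^q$, with 2-jet $x\mapsto(x,0,\dots,0)$ at each node. After a $C^2$-small change, its squared norm equals $|x|^2$ near the nodes. Extend by $|x|^2+|y|^2$ in the Lefschetz charts, and patch over the base as before, using a partition of unity that is constant near the critical values.

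For large $K$, the function $\psi=f+Ku\circ p$ is then strictly plurisubharmonic on all of $V=\operatorname{int}X\setminus S$. The pair $(J,\psi)$ gives the Liouville structure supported by the fibration in the sense of [LVW1]. Hence $\widehat E$ is $(V,\lambda)$ with $\lambda=-d^ce^\psi\in\Lambda(V)$.

Since $d\lambda$ tames $J$, the equivalence of Proposition 3 takes the component of $(V,\lambda)$ to that of $(X,J)$. The leaves of $J$ are the fibres of $p$, so $h(J)$ is the monodromy of $E$. Thus $\Phi$ identifies this component with $\mathcal H_E$, which has dimension $n$ by (1). ∎

## 7. Proofs of the corollaries

Write $\mathrm{Conf}_n$ for the space of unordered configurations of $n$ distinct interior points.

**Proof of Corollary A.** Let $\mathcal H_E^\circ\subset\mathcal H_E$ be the locus where every $\Gamma_z$ is a single curve. In the charts (1), its complement is a union of diagonal hyperplanes. So $\mathcal H_E^\circ$ is connected and $\pi_1\mathcal H_E^\circ\to\pi_1\mathcal H_E$ is onto. The kernel is generated by the meridians at smooth points of this hypersurface, joined to the base point by arbitrary paths.

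The map $\mathcal H_E^\circ\to\mathrm{Conf}_n(D)$ is the covering associated with the Hurwitz orbit of $\mathbf c$. So $\pi_1\mathcal H_E^\circ=\mathrm{Stab}(\mathbf c)$.

At a smooth point of the hypersurface exactly two critical values collide, and a meridian is their full twist. Two essential curves in a planar surface form a simple collection exactly when they are disjoint and non-isotopic. So the based meridians are exactly the listed generators of $N(\mathbf c)$.

If there are no such generators, then $\mathcal H_E=\mathcal H_E^\circ$. This space covers $\mathrm{Conf}_n(D)$ and is therefore aspherical. ∎

The remaining corollaries use an explicit description of $\mathcal H_E$ when the twists commute.

**Lemma 8.** Let $\gamma_1,\dots,\gamma_m\subset P$ be disjoint, essential and pairwise non-isotopic. Suppose that the structure group of the regular part of $E$ reduces to $\langle t_{\gamma_1},\dots,t_{\gamma_m}\rangle\cong\mathbb Z^m$, and that $E$ has $n_i$ critical points with vanishing cycle $\gamma_i$. Put
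$$\mathcal C=\Big\{(Z_i)\in\prod_i\mathrm{Conf}_{n_i}(\Sigma):\ \{\gamma_i:z\in Z_i\}\text{ is simple for every }z\in\Sigma\Big\}.$$
Then $\mathcal H_E$ is the covering of $\mathcal C$ corresponding to the kernel of the natural map $\pi_1\mathcal C\to H_1(\Sigma)^m$.

*Proof.* Consider the points of $\mathcal H$ whose bundles have a reduction to $\mathbb Z^m$ extending the given one over $\partial\Sigma$, with each $\gamma_i$ twisted at $n_i$ points. Such a reduction is unique if it exists, by parallel transport from the boundary. If one point of a chart (1) has this property, all points of the chart do. So these points form a union of components of $\mathcal H$, and the charts show that this union covers $\mathcal C$.

Over a given $(Z_i)$, the $i$th $\mathbb Z$-bundle is described by its branch cuts. These form a 1-chain in $\Sigma$, taken modulo boundaries, whose boundary is $Z_i$ minus a fixed 0-chain in $\partial\Sigma$. So the fibre of the covering is a torsor over $H_1(\Sigma)^m$. Moving the points of $Z_i$ along a loop of configurations adds their tracks to the $i$th chain. This gives the stated monodromy. ∎

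**Proof of Corollary B.** For an annulus fibre, Lemma 8 applies with $m=1$ and $\mathcal C=\mathrm{Conf}_n(\Sigma)$, which is aspherical. For $n=1$ the kernel is the commutator subgroup of $\pi_1\Sigma$. When $\chi(\Sigma)<0$, the group $\pi_1\Sigma$ is free of rank at least two, so its commutator subgroup is free of infinite rank.

For part 2, let $\Sigma$ be an annulus and $P$ a pair of pants. Take each of the three boundary-parallel curves once as a vanishing cycle. Any two of them form a simple collection, but all three do not. So $\mathcal C$ is $(\operatorname{int}\Sigma)^3$ minus the small diagonal.

By Lemma 8, $\mathcal H_E$ is $(\mathbb R^2)^3$ minus all deck translates of the small diagonal. Taking differences of coordinates, this is homotopy equivalent to $\mathbb R^4$ minus an infinite closed discrete set. That space is homotopy equivalent to $\bigvee_{i=1}^\infty S^3$. ∎

**Proof of Corollary C.** We use the standard Lefschetz fibration on $W_{a,b}$, obtained by realizing the Legendrian stabilizations through stabilizations of the annulus open book of $S^3$ [Et2, PV]. Its fibre has $p$ boundary components: two called $\partial_0,\partial_1$, a set $I$ of $a$ others, and a set $I'$ of $b$ others. The vanishing cycles are:

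- one curve parallel to each component in $I\cup I'$;
- a curve $\gamma$ separating $\partial_0\cup I$ from $\partial_1\cup I'$;
- a curve $\gamma'$ separating $\partial_0\cup I'$ from $\partial_1\cup I$.

Suppose $ab=0$. Then there is exactly one vanishing cycle for each boundary component, parallel to it. For $p\ge3$, every proper subcollection of them is simple and the whole collection is not. By Lemma 8, $\mathcal H_E$ is $(\operatorname{int}D)^p$ minus the small diagonal, which is homotopy equivalent to $S^{2p-3}$. For $p=2$, it is $\mathrm{Conf}_2(D)\simeq S^1$.

Suppose $ab>0$. The partitions of $\partial P$ defined by $\gamma$ and $\gamma'$ cross, so the geometric intersection number of these curves is at least $2$. Their twists therefore generate a free group of rank two [FM, Theorem 3.14].

Hurwitz moves on the pair $(\gamma,\gamma')$ preserve its intersection number, so these two critical values never collide. The braid $\sigma_1^2$ acts by conjugation by $(t_\gamma t_{\gamma'})^{\pm1}$, so $\mathrm{Br}_2$ acts freely on the orbit of the pair.

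The other $p-2$ twists are central, so their critical values move independently. They may collide with one another and with either of the two remaining critical values. Indeed, every such collection is simple, because each image of $\gamma$ or $\gamma'$ under $\mathrm{Mod}(P)$ separates $\partial_0$ from $\partial_1$. Hence
$$\mathcal H_E\cong(\operatorname{int}D)^{p-2}\times\widetilde{\mathrm{Conf}_2(D)},$$
where the tilde denotes the universal cover. This space is contractible. In both cases the result follows from $\mathrm{Symp}_c(\widehat E)\simeq\Omega\mathcal H_E$. ∎
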